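\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\Bin}{\BB_{\rm in}}
\newcommand{\Bout}{\BB_{\rm out}}
\newcommand{\sn}{\nabla_{\!\rm tan}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Soliton resolution along all sequences of times]{Soliton resolution along all sequences of times for the focusing energy critical wave equation}
\author{Claude}
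\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing energy critical wave equation in dimensions $3$, $4$ and $5$, without symmetry or size restrictions. We prove that every forward global solution is bounded in the energy space, and that at a finite blow-up time the energy norm either stays bounded or tends to infinity. A bounded solution splits into radiation and finitely many solitons along a subsequence of \emph{every} sequence tending to its maximal time. The radiation, the velocities and the total rest mass at each velocity do not depend on the sequence. We deduce that nonzero solutions with the compactness property are traveling waves. The main tool is an almost monotonicity formula whose error is independent of the number of scales it crosses.
\end{abstract}

\maketitle

\section{Introduction}

Let $3\le d\le5$, $p=\frac{d+2}{d-2}$, $2^*=p+1$ and $a=\frac{d-2}2$. We study real solutions of
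\begin{equation}\label{eq}
\Box u:=\partial_t^2u-\Delta u=F(u):=|u|^{p-1}u,\qquad x\in\R^d .
\end{equation}
By a solution on an interval $I$ we mean one with $\vec u=(u,\partial_tu)\in C(I,\HH)$, where $\HH=\dot H^1\times L^2$, and $u\in L^p_tL^{2p}_x$ locally in time. Each datum in $\HH$ gives a unique solution, with a maximal forward time $T_+$. The energy and the momentum
\[
E=\int e[u]\,dx,\quad e[u]=\tfrac12|\nabla_{t,x}u|^2-\tfrac1{2^*}|u|^{2^*},\qquad P=-\int\partial_tu\,\nabla u\,dx
\]
are conserved. The equation is invariant under translations, Lorentz transformations and the scaling $u\mapsto\lambda^au(\lambda t,\lambda x)$.

A \emph{steady state} is a nonzero $Q\in\dot H^1$ with $-\Delta Q=F(Q)$. Its \emph{rest mass} $M(Q)=E(Q,0)$ is at least that of the ground state $W$. For $|\ell|<1$ put $\gamma_\ell=(1-|\ell|^2)^{-1/2}$ and
\[
Q_\ell(t,x)=Q\big(x_\perp+\gamma_\ell(x_\parallel-t\ell)\big),
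\]
where $x_\parallel$ is the component of $x$ along $\ell$ and $x_\perp=x-x_\parallel$. This traveling wave, or soliton, satisfies
\begin{equation}\label{mass}
(E,P)=\gamma_\ell M(Q)(1,\ell),\qquad 2\gamma_\ell M(Q)\le\|\vec Q_\ell(0)\|_\HH^2\le d\gamma_\ell M(Q).
\end{equation}
We write $\vec Q_\ell[\lambda,c]$ for the data at $t=0$ of $\lambda^{-a}Q_\ell(\frac t\lambda,\frac{x-c}\lambda)$.

The soliton resolution conjecture asserts that bounded solutions split asymptotically into radiation and decoupled solitons. For radial solutions this is known \cite{DKM13,DKModd,DKMM,CDKM,JL}. For radial solutions in dimension $3$, \cite{DKM13} also shows that global solutions are bounded, and that the norm cannot oscillate between bounded and unbounded values at a blow-up time. Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained the decomposition for bounded solutions and $3\le d\le5$. It holds along a sequence of times selected by an averaging argument.

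Chen, Holmer and Shen have recently shown that the conjecture with \emph{fixed} profiles is false for $d=3,5$: a sign-changing soliton may keep changing its shape \cite{CHS3,CHS5}. One must therefore let the profiles depend on the sequence of times, as in the work \cite{JLS} on the harmonic map heat flow. In \cite[Theorem 2.4]{CHS} the same authors prove such a statement, with fixed velocities and rest masses, for \emph{bounded global} solutions \emph{in dimension $3$}. They also classify the solutions with the compactness property in that dimension. The other nonradial results for all times that we know of concern special configurations; see \cite{DKMsmall,CHS5} and the account in \cite[Section 1.1]{CHS}.

Our theorem covers the three dimensions of \cite{DJKM} and both types of maximal time. It assumes no bound.

\begin{theorem}\label{main}
Let $3\le d\le5$ and let $u$ be a solution of \eqref{eq} on $[0,T_+)$, with $T_+$ maximal.

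\smallskip\noindent
{\bf Case I: $T_+<\infty$.} Either $\|\vec u(t)\|_\HH\to\infty$ as $t\to T_+$, or $\vec u$ is bounded in $\HH$. In the second case there are $\vec v_0\in\HH$, $K\ge1$, distinct pairs $(x_k,\ell_k)\in\R^d\times B_1$ and numbers $M_k>0$, $1\le k\le K$, such that every sequence $t_n\to T_+$ has a subsequence along which
\[
\vec u(t_n)=\vec v_0+\sum_{k=1}^K\sum_{j\in\mathcal J_k}\vec Q^j_{\ell_k}[\lambda_n^j,c_n^j]+o_\HH(1),
\]
with $\lambda_n^j/(T_+-t_n)\to0$ and $(c_n^j-x_k)/(t_n-T_+)\to\ell_k$ for $j\in\mathcal J_k$.

\smallskip\noindent
{\bf Case II: $T_+=\infty$.} Then $\vec u$ is bounded in $\HH$. There are a finite energy free wave $u^L$, $K\ge0$, distinct velocities $\ell_k\in B_1$ and numbers $M_k>0$, $1\le k\le K$, such that every sequence $t_n\to\infty$ has a subsequence along which
\[
\vec u(t_n)=\vec u^L(t_n)+\sum_{k=1}^K\sum_{j\in\mathcal J_k}\vec Q^j_{\ell_k}[\lambda_n^j,c_n^j]+o_\HH(1),
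\]
with $\lambda_n^j/t_n\to0$ and $c_n^j/t_n\to\ell_k$ for $j\in\mathcal J_k$.

\smallskip
In both cases the $\mathcal J_k$ are disjoint finite sets, the $Q^j$ are steady states, $\sum_{j\in\mathcal J_k}M(Q^j)=M_k$, and
\begin{equation}\label{ortho}
\frac{\lambda_n^j}{\lambda_n^{j'}}+\frac{\lambda_n^{j'}}{\lambda_n^j}+\frac{|c_n^j-c_n^{j'}|}{\lambda_n^j}\to\infty\qquad(j\ne j').
\end{equation}
\end{theorem}

A solution has the \emph{compactness property} if its whole trajectory is precompact in $\HH$ modulo scaling and space translations. The next statement was conjectured by Duyckaerts, Kenig and Merle, who proved it under a nondegeneracy assumption \cite{DKMcompact}. The case $d=3$ is \cite[Corollary 1.6]{CHS}.

\begin{corollary}\label{rigid}
For $3\le d\le5$, every nonzero solution with the compactness property is a traveling wave $Q_\ell$.
\end{corollary}

\begin{remark}
Compared with \cite{CHS}, the new parts of Theorem \ref{main} are the dimensions $4$ and $5$, the finite time case, and the two boundedness assertions. The last two items are new also for $d=3$.
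\end{remark}

\begin{remark}
The sets $\mathcal J_k$ and the profiles may depend on the subsequence. For the profiles this is unavoidable when $d=3,5$, by \cite{CHS3,CHS5}. We do not decide whether their conformal classes can be fixed; for $d=3$ this is equivalent to an open problem on the Yamabe equation \cite[Theorem 1.5]{CHS}. We do not treat $d\ge6$, and we do not describe the solutions whose norm tends to infinity.
\end{remark}

We now describe the proof. It starts from the self-similar energy of \cite{MZ,KM,DJKM}, which corresponds to a multiplier used for wave maps \cite{ST}. Its weight is singular on the light cone. In \cite{DJKM} the weight is regularized, and the resulting Morawetz estimate grows like the square root of the number of dyadic scales. We keep the exact weight and subtract from the solution a wave carrying the data outside the cone. The error is then quadratic in these data, for any number of scales. In particular the Morawetz integral is finite.

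A time average cannot see a collision at a very small scale. To exclude such collisions, we apply the same formula in a forward and a backward cone around a cluster of solitons, and add the results. The first order terms cancel, and the kinetic energy is bounded by a weighted norm of the data at the central time. We show that this norm decays at the rate needed for a virial argument. The use of both time directions follows the channel of energy method \cite{DKM13,DKMcompact}. Localizing on both sides of a prescribed time and then applying a two-sided estimate at each velocity is also the scheme of \cite{CHS}. Our estimate requires a bound on $\|\vec u\|_\HH$ at the central time only, and this is what yields boundedness.

Finally, a unique continuation argument shows that the energy lying between the clusters is integrable for $dt/t$. The velocities and the rest masses therefore converge.

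The sections are arranged as follows.
\begin{itemize}
\item Section \ref{s2} collects linear and small data estimates.
\item Section \ref{s3} proves the almost monotonicity formula.
\item Section \ref{s4} gives the Morawetz estimate and the radiation term.
\item Section \ref{s5} propagates the vanishing of the kinetic energy to small scales.
\item Section \ref{s6} proves the decomposition and the boundedness.
\item Section \ref{s7} shows that the velocities and rest masses converge.
\item Section \ref{s8} concludes.
\end{itemize}

\section{Preliminaries on free waves and small solutions}\label{s2}

Write $r=|x|$, $\partial=\nabla_{t,x}$, $L=\partial_t+\partial_r$, $\Lambda=x\cdot\nabla+a$ and $Z=t\partial_t+\Lambda$. The tangential gradient is $\sn$. We use the densities
\[
e_1=|\partial u|^2+r^{-2}u^2,\qquad e_2=|\partial u|^2+|u|^{2^*},
\]
and the norms $\|u\|_{S(\Omega)}=\|1_\Omega u\|_{L^p_tL^{2p}_x}$ and $\|\vec u\|_{\HH(\Omega)}=\|\partial u\|_{L^2(\Omega)}$. When $\Omega=\{|x|>R\}$, the latter controls $u/r$ in $L^2(\Omega)$ and $u$ in $L^{2^*}(\Omega)$, and the data extend to $\R^d$ with comparable norm, uniformly in $R$. An unlabeled norm $\|\vec u\|$ is that of $\HH$. Multiplier identities are justified by regularization, since $F(u)\in L^1_tL^2_x$ locally in time. We pass to subsequences without changing notation.

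The following facts are standard consequences of the Strichartz estimates and finite speed of propagation; see \cite[Section 2]{KM} and \cite[Section 6]{DKMcompact}.
\begin{itemize}
\item[(P1)] Small data in $\HH$ give a global scattering solution $v$, called a \emph{small solution}. It is Lipschitz in the data for the norm of $L^\infty\HH\cap S$, and $\|F(v)\|_{L^1L^2}\lesssim\|\vec v(0)\|^p$. If $h$ is a free wave with $\|h\|_{S(t\ge t_0)}$ small, the solution with data $\vec v(t_0)+\vec h(t_0)$ is $v+h+O(\|h\|_{S(t\ge t_0)})$ in that norm for $t\ge t_0$.
\item[(P2)] Suppose that $\vec u(t_0)$ is small in $\HH(|x|>R)$, or that $\|\partial u(t_0)\|_{L^2}+\|u(t_0)\|_{L^{2^*}}$ is small on a ball. Then, in the domain of dependence, $u$ equals a small solution of comparable norm.
\item[(P3)] A fixed Lorentz transformation maps sufficiently small solutions to small solutions of comparable norm. By (P2), it maps solutions to solutions locally, and near spatial infinity.
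\end{itemize}

Let $q=\frac{2(d-1)}{d-2}$. Integration along rays, and the Gagliardo--Nirenberg inequality on the sphere, give for $f\in\dot H^1$
\begin{align}
\|f\|^q_{L^q(\partial B_r)}&\lesssim\|f\|^{q-1}_{L^{2^*}(|x|>r)}\|\nabla f\|_{L^2(|x|>r)},\label{trace}\\
\int_{\partial B_r}|f|^{2^*}&\lesssim\|f\|^{p-1}_{L^q(\partial B_r)}\int_{\partial B_r}\big(|\sn f|^2+r^{-2}f^2\big).\label{sphere}
\end{align}
For $t\ge0$ let $\KK(h,t)$ be the integral over $\R^d$ of
\[
\mathsf k[h]=h^2+(t+r)^2\big(|Lh|^2+|\sn h|^2\big)+(t-r)^2|\partial h|^2 .
\]
For a free wave, $\KK$ is comparable to the conserved conformal energy \cite[Section 6.3]{Hor}. Thus $\KK(h,t)\lesssim\KK(h,t')$ for all $t,t'\ge0$. With $I_k=[2^k,2^{k+1}]$, set
\[
\|h\|_k=\|h\|_{S(t\in I_k,\,|x|<2t)}+\sup_{t\in I_k,\ r<2t}\|h(t)\|_{L^q(\partial B_r)}+\sup_{t\in I_k}\frac1t\Big(\int_{|x|<2t}\mathsf k[h]\Big)^{1/2}.
\]
Times are always restricted to the interval under consideration. Note that $(Zh)^2\lesssim\mathsf k[h]$.

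\begin{lemma}\label{free}
There is $c_0\in(0,1)$ such that every finite energy free wave $h$ satisfies the following.
\begin{itemize}
\item[(a)] For $T>0$,
\[
\|h\|_{S(t\ge T)}+\sup_{t\ge T,\ r>0}\|h(t)\|_{L^q(\partial B_r)}\lesssim\|\vec h\|^{1-c_0}\big(T^{-2}\KK(h,T)\big)^{c_0/2}.
\]
\item[(b)] If $\vec h(t_0)$ is supported in $|x|\lesssim2^l$ for some $0\le t_0\lesssim2^l$, then $\|h\|_k\lesssim2^{-c_0(k-l)}\|\vec h\|$ for $k\ge l$.
\item[(c)] $\sum_{k\in\mathbb Z}\|h\|_k^2\lesssim\|\vec h\|^2$. The same bound holds for small solutions.
\end{itemize}
\end{lemma}

\begin{proof}
Hardy's inequality on $B_{t/2}$ gives $\int(|\sn h|^2+r^{-2}h^2)\lesssim t^{-2}\KK(h,t)$. By \eqref{trace} and \eqref{sphere},
\[
\|h(t)\|_{L^{2^*}}^{2^*}\lesssim\|\vec h\|^{p-1}t^{-2}\KK(h,t).
\]
For (a), use \eqref{trace} again, and interpolate this bound with the energy level Strichartz estimate of time exponent $p_1\in(2,p)$. In (b) we have $\KK\lesssim4^l\|\vec h\|^2$, so (a) applies.

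For (c), split $\vec h(0)$ into pieces $\vec h_l$ supported where $|x|\sim2^l$. By Hardy's inequality, $\sum\|\vec h_l\|^2\lesssim\|\vec h\|^2$. We have $\|h_l\|_k\lesssim\|\vec h_l\|$ for all $k$, and $\|h_l\|_k=0$ for $l\ge k+C$. Now use (b) and Young's inequality. Small solutions are handled by Duhamel's formula.
\end{proof}

By density of compactly supported data, we also have $\|h(t)\|_{L^{2^*}}\to0$ as $t\to\infty$, and $\sup_{t\ge0}\|\vec h(t)\|_{\HH(|x|<t-R)}\to0$ as $R\to\infty$.

The next lemma is a variant of Levine's argument \cite{Lev}.

\begin{lemma}\label{levine}
If $u$ is a solution on $[-2,2]$ with $E\le A$ and $\sup_t\|\vec u(t)\|_{\HH(|x|>R)}\le1$, then $\int_{-1}^1\int e_2\,dx\,dt\le C(A,R)$.
\end{lemma}

\begin{proof}
Let $y(t)=\int\varphi u^2$, where $\varphi$ is a cutoff equal to $1$ on $B_R$. Then
\[
\tfrac12y''=\int\big((\partial_tu)^2-|\nabla u|^2+|u|^{2^*}\big)+O(1).
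\]
Adding $mE$ with $2<m<2^*$ gives $y''\ge c\int e_2-C$. Also $y\le C(\int e_2)^{2/2^*}$. Integrate against $\theta^d$, where $\theta\ge0$ is a time cutoff. Since $|(\theta^d)''|\lesssim\theta^{d-2}=(\theta^d)^{2/2^*}$, Young's inequality absorbs the term containing $y$.
\end{proof}

\begin{lemma}\label{cacc}
Let $\psi$ be a space-time cutoff and $X=\partial_t+b(t,x)\cdot\nabla$, with $|b|\le\beta<1$ on $\supp\psi$. If $\Box Y=VY+g$ and $\|V1_{\supp\psi}\|_{L^\infty_tL^{d/2}_x}\le c(\beta)$, then
\[
\iint\psi^2|\partial Y|^2\lesssim_\beta\iint\big(\psi^2(XY)^2+|\partial\psi|^2Y^2\big)+\Big|\iint\psi^2gY\Big|.
\]
\end{lemma}

\begin{proof}
Multiply the equation by $\psi^2Y$. Use $|\nabla Y|^2-(\partial_tY)^2\ge c_\beta|\partial Y|^2-C_\beta(XY)^2$, and absorb the potential by Sobolev's inequality in $x$.
\end{proof}

\section{An almost monotonicity formula}\label{s3}

In the cone $|x|<t$ let $\tau=(t^2-r^2)^{1/2}$, and define the self-similar energy density
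\begin{equation}\label{L}
\LL[w]=\frac t\tau\Big(\frac{(Zw)^2}{2t^2}+\frac{|\sn w|^2}2+\frac{\tau^2(\partial_rw)^2}{2t^2}+\frac{d(d-2)w^2}{8t^2}-\frac{|w|^{2^*}}{2^*}\Big).
\end{equation}
Expanding the first square gives
\begin{equation}\label{Lexp}
\LL[w]=\frac t\tau\Big(e[w]+\frac{\partial_tw\,\Lambda w}t+O\Big(\frac{|w|\,|x\cdot\nabla w|+w^2}{t^2}\Big)\Big).
\end{equation}
Suppose that $\Box w=F(w)+f$. In the variables $s=\log t$, $y=x/t$, the function $\tilde w=t^aw$ satisfies $\tilde w_s=t^aZw$ and
\[
\tilde w_{ss}-2y\cdot\nabla\tilde w_s-(d-1)\tilde w_s-\tfrac1\rho\dv\big(\rho\nabla\tilde w-\rho(y\cdot\nabla\tilde w)y\big)+\tfrac{d(d-2)}4\tilde w=F(\tilde w)+t^{a+2}f,
\]
where $\rho=(1-|y|^2)^{-1/2}$. Multiply by $\psi(y)\rho\tilde w_s$, with $\psi\in C_c^\infty(B_1)$, and use $\dv(\rho y)=(d-1)\rho+\rho^3$. This yields
\begin{multline}\label{id}
\frac d{dt}\int\psi(x/t)\LL[w]=\int\psi(x/t)\Big(\frac{fZw}\tau-\frac{(Zw)^2}{\tau^3}\Big)\\
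+O_\psi\Big(\int_{x/t\in\supp\nabla\psi}\frac{|Zw|}{t^2}\Big(|\partial w|+\frac{|w|}t\Big)\Big).
\end{multline}

Below, a cutoff $\chi\in C_c^\infty(B_1)$ is evaluated at $x/t$. For any function $g$,
\begin{equation}\label{comm}
\iint t\,|[\Box,\chi]g|^2\,dx\,dt\lesssim_\chi\sum_k\|g\|_k^2 .
\end{equation}

\begin{prop}\label{mono}
There is $\eps_1=\eps_1(d)>0$ with the following property. Let $0<\delta<1$, $0<\eps\le\eps_1\delta^2$, and $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_\delta$. Let $u$ be a solution on $[T,T']$, $T>0$. Let $h$ be a free wave with $\|\vec h\|\le\eps$ and $\vec h(T)=\vec u(T)$ on $|x|>T/2$. Assume that for all $k$
\begin{equation}\label{outer}
\|u\|_{S(t\in I_k,\ \delta t<|x|<t)}+\sup_{t\in I_k,\ \delta t<r<t}\|u(t)\|_{L^q(\partial B_r)}\le\eps .
\end{equation}
Then there is a function $v$ with $\vec v(T)=\vec h(T)$ and
\begin{equation}\label{vh}
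\sum_k\|v-h\|_k^2\lesssim\eps^2\|\vec h\|^2,
\end{equation}
such that $w=u-(1-\chi)v$ vanishes for $|x|>t-c_\chi T$, with $c_\chi>0$, and
\begin{equation}\label{lyap}
\int_{|x|<\delta T'}\LL[u](T')+\frac12\iint\frac{(Zw)^2}{\tau^3}\le\int\LL[w](T)+\frac12\iint t\,|[\Box,\chi]v|^2 .
\end{equation}
Moreover
\begin{equation}\label{Zu}
\iint_{|x|<t}\frac{(Zu)^2}{t^3}\lesssim\iint\frac{(Zw)^2}{\tau^3}+\|\vec h\|^2 .
\end{equation}
The implicit constants depend only on $d$.
\end{prop}

\begin{proof}
We solve
\[
\Box v=1_{|x|\ge t}F(u)+G(v),\qquad G(v)=1_{\delta t<|x|<t}\;v\int_0^1F'\big(u-s(1-\chi)v\big)\,ds,
\]
with $\vec v(T)=\vec h(T)$. By (P2), the first source has $L^1L^2$ norm $O(\|\vec h\|^p)$. By Lemma \ref{free}(c), its Duhamel integral has the same bound in the norm $(\sum\|\cdot\|_k^2)^{1/2}$. The second source is supported in $|x|<t$, and
\[
\|G(v)\|_{L^1L^2(I_l)}\lesssim(\eps+\|v\|_l)^{p-1}\|v\|_l .
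\]
Differences obey the corresponding bound, since $p>2$. By Lemma \ref{free}(b), the contribution of $I_l$ to the $k$-th norm is at most $C2^{-c_0(k-l)}$ times this quantity if $k\ge l$, and is zero otherwise. Young's inequality and the contraction principle give $v$ and \eqref{vh}.

By construction, $(1-\chi)G(v)=F(u)-F(w)$ for $|x|<t$. Choose $c_\chi\le\frac12$ such that $\chi=0$ for $|y|\ge1-c_\chi$. In the region $|x|>t-c_\chi T$, the function $w$ has zero data and solves $\Box w=1_{|x|<t}F(w)$. Hence it vanishes there. It follows that, everywhere,
\[
\Box w=F(w)+[\Box,\chi]v .
\]
Apply \eqref{id} with $\psi=1$ on the support of $w$, and use $fZw/\tau\le\frac12(Zw)^2/\tau^3+\frac12tf^2$. This proves \eqref{lyap} with $\int\LL[w](T')$ as first term.

For $\delta t<r<t$ we have $\|w\|_{L^q(\partial B_r)}\lesssim\eps$. By \eqref{sphere} and $\eps^{p-1}\le\eps_1\delta^2$, the integral of \eqref{L} over $\partial B_r$ is nonnegative. For $r<\delta t$ we have $w=u$. This proves \eqref{lyap}. Finally, \eqref{Zu} follows from $Zu=Zw+(1-\chi)Zv$.
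\end{proof}

\section{Control near the light cone and a Morawetz estimate}\label{s4}

We treat the two cases of Theorem \ref{main} together. A \emph{cone solution} is a solution $u$ on $(0,t_*]$ or on $[t_*,\infty)$, with $t_*>0$, which equals a small solution $v^*$ on $\{|x|\ge t\}$. The norm of $v^*$ is required to be below a constant depending only on $d$. We put $t_\infty=0$ in the first case and $t_\infty=\infty$ in the second.

Fix a cone solution. Given $t_n\to t_\infty$, let $u_n(t,x)=t_n^au(t_nt,t_nx)$, and define $v_n$ from $v^*$ in the same way. Lemma \ref{levine} and Lemma \ref{free}(c) give
\begin{equation}\label{avg}
\frac1t\int_t^{2t}\!\!\int e_2\le C\quad\text{for $t$ near $t_\infty$},\qquad\|v_n\|_k\to0\quad\text{for each }k.
\end{equation}

\begin{lemma}\label{layer}
For each $\eps>0$ there is $\beta<1$ such that \eqref{outer} holds with $\delta=\beta$ on all intervals $I_k$ close enough to $t_\infty$.
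\end{lemma}

\begin{proof}
\emph{Step 1: defect measures on the cone.} Let $t_n\to t_\infty$. After extraction, $u_n\to U$ weakly in $H^1_\loc(\{|x|<2t\})$ and almost everywhere. The limit is a weak solution and vanishes for $|x|>t$. We may also assume that
\[
\partial_\alpha(u_n-U)\,\partial_\gamma(u_n-U)\rightharpoonup\mu_{\alpha\gamma},\qquad|u_n-U|^{2^*}\rightharpoonup\nu
\]
as measures. Let $\mu_{\rm tan}$ be the limit of $|\sn(u_n-U)|^2$ away from $x=0$. Test the equations of $u_n$ and $U$ with $\psi u_n$ and $\psi U$. With the Brezis--Lieb lemma, this gives
\begin{equation}\label{tr}
\nu=\sum_{i=1}^d\mu_{ii}-\mu_{00}=\mu_{\rm tan}+\mu(L,\partial_r-\partial_t).
\end{equation}
Let $g=\mathrm{diag}(-1,1,\dots,1)$. The stress-energy tensors of $u_n$ converge to a divergence free tensor. By \eqref{tr}, it equals $\mu-\frac1d\nu g$ plus a locally integrable function.

Test its divergence with $\omega\psi((t-r)/\omega)X$, where $X$ is a compactly supported vector field, $\psi\in C_c^\infty(\R)$ and $\psi'(0)=1$. Letting $\omega\to0$, we find
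\[
\mu(X,L)=\tfrac1d\,g(X,L)\,\nu\qquad\text{on }\{r=t\}.
\]
Taking $X$ parallel to $L$ gives $\mu(L,L)=0$ there, hence $\mu(L,\cdot)=0$ by Cauchy--Schwarz. Taking $X$ parallel to $\partial_t$ then gives $\nu=0$. By \eqref{tr},
\begin{equation}\label{cone}
\mu(L,L)=\mu_{\rm tan}=0\qquad\text{on }\{r=t\}.
\end{equation}

\emph{Step 2: linearization.} Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $0<\omega<1/16$ put
\[
z_n=\zeta\Big(\frac{t-r}\omega\Big)(u_n-v_n),\qquad K_\omega=\limsup_n\int_{1/4}^{1/2}\KK(z_n,t)\,dt .
\]
Since $u_n-v_n$ vanishes for $r\ge t$, Poincar\'e's inequality gives $\|\vec z_n\|\lesssim\|\vec u_n-\vec v_n\|$ and $\|z_n\|_{L^2}\lesssim\omega\|\vec u_n-\vec v_n\|$. The cutoff is annihilated by $L$ and $\sn$. Hence \eqref{avg} and \eqref{cone} imply that $K_\omega\to0$ as $\omega\to0$.

Choose $s_n\in[\frac14,\frac12]$ with $\|\vec z_n(s_n)\|\le C$ and $\KK(z_n,s_n)\lesssim K_\omega+o(1)$, where $C$ does not depend on $\omega$. Let $h_n$ be the free wave with data $\vec z_n(s_n)$ at time $s_n$. For small $K_\omega$, Lemma \ref{free}(a), (P1) and finite speed of propagation give
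\begin{equation}\label{lin}
u_n=v_n+h_n+O\big(K_\omega^{c_0/2}\big)+o(1)\qquad\text{on }\{t\ge1,\ |x|>t-\omega\}.
\end{equation}
The errors are measured in $L^\infty\HH\cap S$, and \eqref{lin} holds as long as $u_n$ is defined.

By Lemma \ref{free}(a) and \eqref{avg}, the two norms in \eqref{outer}, taken for $u_n$ on $\{1\le t\le2,\ t-\omega<r<t\}$, are smaller than $\eps$ for small $\omega$ and large $n$. If the lemma were false, we could choose $t_n$ contradicting this for every $\omega$.
\end{proof}

We fix $\beta\ge\frac12$ corresponding to a sufficiently small $\eps=\eps(d)$. The next estimate removes the logarithmic growth from \cite[Proposition 3.1]{DJKM}.

\begin{prop}\label{morawetz}
A cone solution satisfies $\iint_{|x|<2t}(Zu)^2\,t^{-3}\,dx\,dt<\infty$.
\end{prop}

\begin{proof}
The region $|x|>t$ is covered by Lemma \ref{free}(c). By \eqref{avg}, every dyadic interval near $t_\infty$ contains a time at which $\|\vec u\|\le C$. Let $T<T'$ be two such times.

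Apply Proposition \ref{mono} on $[T,T']$ in the time variable $t+T$, with $\delta=\beta$, a fixed $\chi$, and $\vec h(T)=\vec v^*(T)$. Hypothesis \eqref{outer} follows from Lemma \ref{layer} and the smallness of $v^*$. The two boundary terms in \eqref{lyap} are bounded, and so is the last term, by \eqref{comm}. Thus \eqref{Zu} gives
\[
\int_T^{T'}\!\!\int_{|x|<t}(Zu+T\partial_tu)^2\,t^{-3}\le C,
\]
uniformly in $T$ and $T'$. By \eqref{avg}, we also have $T^2\int_T^{T'}\|\partial_tu\|_{L^2}^2t^{-3}dt\le C$.
\end{proof}

We will use the following result \cite[Theorem 1]{DKMglobal}: \emph{for $3\le d\le5$, every solution with the compactness property is global.} The exclusion of self-similar solutions that it contains goes back to \cite[Section 6]{KM}.

\begin{prop}\label{rad}
For every sequence $t_n\to t_\infty$, we have $u_n\to0$ in $L^2_\loc(\{|x|<2t\})$. After increasing $\beta<1$,
\begin{equation}\label{radiation}
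\|\vec u(t)-\vec u^L(t)\|_{\HH(|x|>\beta t)}\to0\qquad\text{as }t\to t_\infty,
\end{equation}
where $u^L=v^*$ if $t_\infty=0$, and $u^L$ is a finite energy free wave if $t_\infty=\infty$.
\end{prop}

For bounded global solutions, $u^L$ is the radiation term constructed in \cite{DKMsp}.

\begin{proof}
We keep the notation of the proof of Lemma \ref{layer}. Proposition \ref{morawetz} gives $ZU=0$. Hence $U=t^{-a}\Psi(x/t)$, with $\Psi\in H^1$ supported in $\overline{B_1}$. In $B_1$, $\Psi$ solves an elliptic equation with critical growth, so it is locally bounded \cite{Tru}. Near $\partial B_1$ it belongs to $L^{2p}$, by Lemma \ref{layer}. Thus $U$ is a solution with the compactness property. If $\Psi\ne0$, its $S$ norm diverges at $t=0$, which is impossible. So $U=0$.

Now $\partial_tu_n+\frac rt\partial_ru_n\to0$ in $L^2_\loc$, and \eqref{tr} becomes
\[
\nu=\mu_{\rm tan}+(1-r^2/t^2)\,\mu(\partial_r,\partial_r).
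\]
Integrate \eqref{sphere} against a nonnegative function of $(t,r)$ supported in $\beta t<r<t$. By Lemma \ref{layer}, the integral of $\nu$ is at most half that of $\mu_{\rm tan}$. Hence $\mu=0$ in this open region. With \eqref{cone}, we get $K_\omega=0$ for $\omega=(1-\beta)/16$. So the errors in \eqref{lin} tend to zero, and since $\KK(h_n,1)\to0$,
\begin{equation}\label{chan}
\sup_{t\ge1}\|\vec h_n(t)\|_{\HH(|x|<t-\omega)}\to0 .
\end{equation}

Suppose that $t_\infty=0$, and evaluate \eqref{lin} and \eqref{chan} at $t=t_*/t_n$. We get
\[
\|\vec h_n\|\le\|\vec u(t_*)-\vec v^*(t_*)\|_{\HH(t_*-\omega t_n<|x|<t_*)}+o(1)\to0,
\]
as in the channel of energy argument of \cite[Section 8]{DJKM}. This gives \eqref{radiation} with $\beta$ replaced by $1-\omega$.

Suppose that $t_\infty=\infty$. Undo the scaling of $h_n$, and add the free wave to which $v^*$ scatters. We obtain free waves $g_n$, bounded in $\HH$, with
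\[
\sup_{t\ge t_n}\Big(\|\vec u-\vec g_n\|_{\HH(|x|>t-\omega t_n)}+\|\vec g_n\|_{\HH(|x|<t-\omega t_n)}\Big)\to0 .
\]
For $t_m>t_n$, evaluation at time $t_m$ shows that $\langle\vec g_m-\vec g_n,\vec g_n\rangle_\HH\to0$ as $n\to\infty$. Along a subsequence on which $\|\vec g_n\|$ converges, $g_n$ is therefore a Cauchy sequence. Its limit $u^L$ satisfies $\|\vec u-\vec u^L\|_{\HH(|x|>t-R)}\to0$ as $t\to\infty$, for every $R$. This property determines $u^L$, which thus does not depend on $(t_n)$. Again \eqref{radiation} follows, with $1-\omega$ in place of $\beta$.
\end{proof}

\section{Propagation of the vanishing condition to small scales}\label{s5}

In this section $u$ is any solution on an interval $[-T_*,T_*]$. Define
\[
\Bin(T)=\int_{|x|<T}\frac{r^2}{T^2}\,e_1(0),\quad\Bout(T)=\int_{|x|>T}e_1(0),\quad\kappa(T)=\frac1T\int_{-T}^T\|\partial_tu\|_{L^2}^2\,dt,
\]
and put $\BB=\Bin+\Bout$ and $H=\BB+\kappa$. We have $T\BB'(T)=-2\Bin(T)$, and $H(T)\le(T'/T)^2H(T')$ for $T\le T'$.

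\subsection{Control away from the axis}

\begin{lemma}\label{axis}
Let $0<\delta<1$. If $H(T)\le c_\delta$, then
\begin{gather}
\frac1T\int_{-T/2}^{T/2}\int\min(1,r^2/T^2)\,\big(e_1+|u|^{2^*}\big)\lesssim H(T),\label{ax1}\\
\|u\|^2_{S(|t|\le T/2,\ |x|>\delta T)}+\sup_{|t|\le T/2}\|\vec u(t)\|^2_{\HH(|x|>\delta T)}\lesssim_\delta H(T).\label{ax2}
\end{gather}
\end{lemma}

\begin{proof}
Take $T=1$ and write $H=H(1)$. The region $|x|>1+|t|$ is controlled by (P2). Integrating $\partial_tu$ in time gives $\sup_{|t|\le1}\|u(t)\|^2_{L^2(B_4)}\lesssim H$. Put $\psi=\min(r,3(4-r)_+)$, $\theta=1-|t|$ and $X=\iint\theta\psi^2|\nabla u|^2$, where $t$ ranges over $[-1,1]$.

Since $\partial_te=\dv(\partial_tu\nabla u)$ and $\theta$ decreases with $|t|$,
\[
\iint\theta\psi^2e\le C\big(H+\sqrt{HX}\big).
\]
Multiplying \eqref{eq} by $\theta\psi^2u$ gives
\[
\Big|\iint\theta\psi^2N\Big|\le C\big(H+\sqrt{HX}\big),\qquad N=|\nabla u|^2-(\partial_tu)^2-|u|^{2^*}.
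\]
Now $e-N/2^*\ge|\nabla u|^2/d$. Hence $X\lesssim H$, and the second estimate also bounds $\iint\theta\psi^2|u|^{2^*}$. This proves \eqref{ax1}.

By \eqref{ax1}, each subinterval of $[-\frac12,\frac12]$ of length $\delta/4$ contains a time at which $\|\vec u\|^2_{\HH(|x|>\delta/2)}\lesssim_\delta H$. Then (P2) gives \eqref{ax2}.
\end{proof}

\subsection{A two-sided estimate}

\begin{prop}\label{two}
There are $\eps_0>0$, $\alpha\in(0,1)$ and $C$, depending only on $d$, and for each $A$ a number $T_0\ge1$, such that the following holds. Suppose that
\[
\|\vec u(0)\|\le A,\qquad\|\vec u(0)\|_{\HH(|x|>1)}\le\eps_0,\qquad\eta:=H(T_*)\le\eps_0^2 .
\]
Then, for $T_0\le T\le T'\le T_*$,
\begin{equation}\label{decay}
\kappa(T)\le C(\BB(T)+\eta),\qquad\BB(T')\le(T/T')^\alpha\BB(T)+C\eta .
\end{equation}
\end{prop}

\begin{proof}
We will choose first a cutoff $\chi\in C_c^\infty(B_{1/8})$, with $0\le\chi\le1$ and $\chi=1$ on some $B_\delta$. We then choose a small $\eps_2$, and finally $\eps_0$ and $T_0$. Call $T$ \emph{good} if $H\le\eps_2^2$ on $[T,T_*]$. Let $T\le T_*/8$ be good. In Steps 1 and 2, $\BB$, $\Bin$ and $\Bout$ are evaluated at $T$.

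\emph{Step 1: adding two monotonicity formulas.} Let $\varphi$ be a cutoff at scale $T$, equal to $1$ on $B_{T/8}$ and supported in $B_{T/4}$. Let $h$ be the free wave with data $(1-\varphi)\vec u(0)$, so that $\|\vec h\|^2\lesssim\BB$. By \eqref{ax1}, there is $t^*\in[T_*/4,T_*/2]$ such that
\begin{equation}\label{top}
\|\partial_tu(t^*)\|^2_{L^2}+\int\min(1,r^2/T_*^2)\big(e_1+|u|^{2^*}\big)(t^*)\lesssim\eta .
\end{equation}
Apply Proposition \ref{mono} for $0\le t\le t^*$, in the time variable $t+T$. Hypothesis \eqref{outer} holds with $\eps=C_\delta\eps_2$: on the $k$-th interval, use \eqref{ax2} at the scale $\min(2^{k+2},T_*)$ with $\delta/4$ in place of $\delta$. By \eqref{Lexp} and \eqref{top}, the first term of \eqref{lyap} is at least $E(u)-C_\delta\eta$. Also $\vec w(0)=\varphi\vec u(0)$.

Do the same for $u(-t)$. In the sum of the two initial terms, the contributions of $\partial_tw\,\Lambda w$ in \eqref{Lexp} cancel. The weight $t/\tau$ is at least $1$ and equals $1+O(r^2/T^2)$. The sum is therefore at most
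\[
2E(\varphi\vec u(0))+C\Bin\le2E(u)-c\Bout+C\Bin+C\BB^{2^*/2}.
\]
Let $\mathcal D(T)$ be the sum of the two integrals $\iint(Zw)^2/\tau^3$. Let $\mathcal R$ be the sum of the two integrals $\iint(t+T)|[\Box,\chi]v|^2$. We have proved that
\begin{equation}\label{sum}
\mathcal D(T)+\Bout\le C\big(\Bin+\BB^{2^*/2}+\mathcal R\big)+C_\delta\eta .
\end{equation}

\emph{Step 2: the incoming wave.} We estimate the forward half of $\mathcal R$; the other half is symmetric. By \eqref{vh} and \eqref{comm}, $v-h$ contributes at most $C_\chi\eps_2^2\BB$. For $t\le T/2$, the values of $h$ on the support of $\chi$ depend only on the data in $B_T$. They contribute at most $C_\chi\Bin$.

For $t\ge T/2$ we use the past. Put $R=T_*/2+T/4$. In $|x|>|t|+T/4$, the solution $u$ equals the small solution with data $\vec h(0)$. By (P1) and \eqref{ax2},
\[
\|\vec h(-T_*/2)\|^2_{\HH(|x|>R)}\lesssim\BB^p+\eta .
\]
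Extending these exterior data, we write $h=h_1+h_2$, where $h_1,h_2$ are free waves, $\|\vec h_2\|^2\lesssim\BB^p+\eta$, $\|\vec h_1\|^2\lesssim\BB$, and $(g_0,g_1)=\vec h_1(-T_*/2)$ is supported in $\overline{B_R}$. The wave $h_2$ contributes at most $C_\chi(\BB^p+\eta)$.

Let $(t,x)$ be in the support of $\chi$, with $t\ge T/2$, so that $|x|\le3t/8$. Put $s=t+T_*/2$. For $|z|=R-\xi$ with $\xi\ge0$, we have
\[
s-|x-z|\ge t/8+\xi .
\]
If $d=3$ or $5$, Huygens' principle gives $h_1(t,x)=0$. If $d=4$, then
\[
h_1(t,x)=\int(\Gamma g_1+\partial_s\Gamma\,g_0)\,dz,\qquad\Gamma=c\,(s^2-|x-z|^2)^{-3/2},
\]
and $|\partial^j\Gamma|\lesssim R^{-3/2}(t+\xi)^{-3/2-j}$ for $j\le2$. Put $G(\xi)^2=\int_{|z|=R-\xi}(g_1^2+\xi^{-2}g_0^2)$. Hardy's inequality in the ball gives $\|G\|_{L^2}^2\lesssim\BB$. By Cauchy--Schwarz on spheres,
\[
|h_1|+t|\partial h_1|\lesssim m(t):=\int_0^R(t+\xi)^{-3/2}G(\xi)\,d\xi .
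\]
Schur's test with the weight $\xi^{-1/2}$ gives $\int_0^\infty t\,m(t)^2dt\lesssim\BB$. Since $\|[\Box,\chi]h_1\|_{L^2(\R^4)}\lesssim\|\chi\|_{H^2}m(t)$, the contribution of $h_1$ is at most $C\|\chi\|_{H^2}^2\BB$, with $C$ independent of $\chi$. A point has zero $H^2$ capacity in $\R^4$, so we may choose $\chi$ with $\|\chi\|_{H^2}$ as small as we wish.

With $\chi$ now fixed, take $\eps_2$ small. The multiples of $\Bout$ on the right of \eqref{sum} are absorbed, and
\begin{equation}\label{hole}
\mathcal D(T)+\Bout(T)\le C(\Bin(T)+\eta)\qquad\text{for good }T\le T_*/8 .
\end{equation}

\emph{Step 3: conclusion.} Let $Z_T=(t+T)\partial_t+\Lambda$, so that $T\partial_tu=Z_{2T}u-Z_Tu$. Apply \eqref{hole} and \eqref{Zu} with $T$ and $2T$, and use (P2) for $|x|>T+|t|$. We obtain $\kappa(T)\le C(\BB(T)+\eta)$ for good $T\le T_*/16$.

For $T\ge T_*/16$ we have $H(T)\le256\eta$. Thus these $T$ are good if $\eps_0$ is small, and \eqref{decay} is trivial for them. If $T\ge T_0$ is good, then
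\[
H(T)\le C(\BB(T)+\eta)\le C(\eps_0^2+A^2/T_0^2)\le\eps_2^2/4
\]
for suitable $\eps_0$ and $T_0$. Hence $T/2$ is good. By induction every $T\ge T_0$ is good.

Finally, \eqref{hole} gives $T\BB'=-2\Bin\le-\alpha(\BB-C\eta)$ on $[T_0,T_*/8]$ for some $\alpha\in(0,1)$. Integration yields the second bound in \eqref{decay}.
\end{proof}

\subsection{Improved decay and the virial identity}

\begin{prop}\label{small}
Let $u_n$ be solutions on $[-T_n,T_n]$, where $T_n\to\infty$. Suppose that $\|\vec u_n(0)\|\le A$, $\|\vec u_n(0)\|_{\HH(|x|>1)}\le\eps_0$ and $\eta_n=H_n(T_n)\to0$. Then, after extraction,
\[
\sup_{T\ge1}\,T\lim_n\BB_n(T)<\infty,\qquad\lim_n\kappa_n(T)=0\quad\text{for every }T .
\]
\end{prop}

\begin{proof}
By \eqref{decay} and the theorems of Ascoli and Helly, we may assume that $\BB_n\to\BB$ locally uniformly and $T\kappa_n(T)\to N(T)$ pointwise. For $T_0\le T\le T'$,
\begin{equation}\label{limdecay}
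N(T)\le CT\BB(T),\qquad\BB(T')\le(T/T')^\alpha\BB(T).
\end{equation}
In Steps 1 to 3 we assume that $T\BB(T)$ is unbounded and reach a contradiction. Choose $R_j\to\infty$ such that $\Theta_j=R_j\BB(R_j)$ tends to infinity and is the maximum of $T\BB(T)$ on $[T_0,R_j]$. Put
\[
Y_j(t,x)=\BB(R_j)^{-1/2}R_j^a\,u_{n_j}(R_jt,R_jx).
\]
If $n_j$ grows fast enough, then $\eta_{n_j}=o(\BB(R_j))$, and the functionals of $Y_j$ satisfy
\begin{equation}\label{Yb}
\BB[Y_j](1)\to1,\qquad\limsup_jH[Y_j](R)\lesssim\max(R^{-1},R^{-\alpha})\quad(R>0).
\end{equation}
By \eqref{ax2}, $Y_j$ is locally bounded in energy and in $S$ on $\{x\ne0\}$, and $\Box Y_j\to0$ there locally in $L^1L^2$. Let $Y$ be a weak limit. It is a free wave on $\{x\ne0\}$, and its data are the weak limit of those of $Y_j$.

\emph{Step 1: $\vec Y(0)=0$.} Let $Y'=Y$ if $d\ge4$. If $d=3$, let $Y'=Y-\bar Y$, where the bar denotes the spherical mean. The function $V=\partial_tY'$ satisfies
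\[
\frac1R\int_{-R}^R\|V\|^2_{L^2(\R^d)}\,dt\to0\qquad\text{as }R\to\infty .
\]
It solves $\Box V=0$ across the axis. For $d\ge4$ this holds because points have zero $H^2$ capacity. For $d=3$ it suffices to use test functions $\phi$ with zero spherical mean. These vanish on the axis, so $\|\Box(\phi\,\chi(x/\rho))\|_{L^2}\lesssim\rho^{1/2}$ for a fixed cutoff $\chi$.

The Fourier transform of $V$ in $x$ has the form $A_1(\xi)\cos t|\xi|+A_2(\xi)\sin t|\xi|$. Fatou's lemma gives $A_1=A_2=0$. Thus $Y'$ is independent of time and harmonic on $\R^d\setminus\{0\}$, with $\int_{|x|>R}e_1[Y']\lesssim R^{-1}$ for $R\le1$. Its expansion contains only decaying terms, of size $r^{2-d-k}$ in degree $k$. The last bound requires $d-2+2k\le1$. Hence $Y'=0$.

For $d=3$ it remains to treat $\bar Y$. We use the radial argument of \cite{DKM13}. The function $\phi_n=r\bar u_n$ solves $(\partial_t^2-\partial_r^2)\phi_n=r\overline{F(u_n)}$. Integrate along the characteristics up to the times $\pm T_n/2$, and use (P2) and \eqref{ax2}. For $R\ge1$ this gives
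\begin{equation}\label{monopole}
\|\partial_{t,r}\phi_n(0)\|_{L^2(R,\infty)}\lesssim\BB_n(R)^{5/2}+\eta_n^{1/2}.
\end{equation}
After normalization, \eqref{monopole} shows that $\partial_t\bar Y(0)=0$ and that $r\bar Y(0,r)$ is constant. Now sum \eqref{monopole} over the dyadic scales $R$ between a fixed $R_0\ge T_0$ and $R_j$. On this range, $R^{1/2}\BB(R)^{5/2}\le C\Theta_j^{1/2}R^{-2\alpha}$. For $n_j$ large enough we get
\[
|\bar Y_j(0,1)|=\Theta_j^{-1/2}|\phi_{n_j}(0,R_j)|\le CR_0^{-2\alpha}+o(1).
\]
As $R_0$ is arbitrary, the constant is zero.

\emph{Step 2: strong convergence.} Let $\mu_{\alpha\gamma}$ be the defect measures of $\partial(Y_j-Y)$ on $\{x\ne0\}$. Multiplication of the equation by $Y_j-Y$ and conservation of momentum give
\[
\mu_{00}=\sum_i\mu_{ii},\qquad\partial_t\mu_{0i}=\sum_k\partial_k\mu_{ik}.
\]
Let $\phi$ be smooth, radial and convex, with bounded gradient, zero on $B_\rho$, and with positive definite Hessian for $|x|>\rho$. Test the second identity with $\zeta(t/R,x/R)\partial_i\phi$, where $\zeta\ge0$ is a cutoff supported in the unit ball and equal to $1$ near $0$. By \eqref{Yb},
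\[
\sum_{i,k}\int\zeta(t/R,x/R)\,\partial_{ik}\phi\,d\mu_{ik}\lesssim R^{-1}\mu_{00}(\{|t|<R\})\lesssim R^{-\alpha}\qquad(R\ge1).
\]
Letting $R\to\infty$ and then $\rho\to0$ gives $\mu=0$. By the local energy inequality and Step 1, $\vec Y_j(0)\to0$ strongly in $H^1\times L^2$ on every annulus.

\emph{Step 3: contradiction.} For $R>1$,
\[
\BB[Y_j](1)\le R^{-2}\BB[Y_j](1/R)+\BB[Y_j](R)+\int_{1/R<|x|<R}e_1[Y_j](0).
\]
By \eqref{Yb} and Step 2, $1\lesssim R^{-1}+R^{-\alpha}$, which is false for large $R$. Therefore $\BB(T)\lesssim1/T$. By \eqref{limdecay}, the nondecreasing function $N$ is bounded.

\emph{Step 4: the virial identity.} Let $\zeta$ equal $1$ on $B_1$ and be supported in $B_2$. Then
\[
\frac d{dt}\int\zeta(x/R)\,\partial_tu\,\Lambda u=-\int(\partial_tu)^2+O\Big(\int_{|x|>R}\big(e_1+|u|^{2^*}\big)\Big).
\]
Take $u=u_n$ and $R=KT$ with $K\ge8$. Integrate against a time cutoff equal to $1$ on $[-T,T]$ and supported in $[-2T,2T]$. By (P2), the error contributes $O(T\BB_n(R/2))$. By \eqref{ax1},
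\[
\int_{-2T}^{2T}\int_{|x|<2R}(\Lambda u_n)^2\lesssim R^3H_n(2R).
\]
Letting $n\to\infty$, we obtain
\[
N(T)\le CK\big(N(2T)-N(T)\big)^{1/2}+C/K .
\]
Let $T\to\infty$ and then $K\to\infty$. We conclude that $N=0$.
\end{proof}

\section{Characterization of solutions along an arbitrary time sequence}\label{s6}

\begin{lemma}\label{regular}
For $\beta<1$ there is $\eps_\beta>0$ with the following property. Let $X=\partial_t+b\cdot\nabla$, with $b$ smooth and $|b(0,x_0)|\le\beta$. Let $u_n$ be solutions with $Xu_n\to0$ in $L^2$ near $(0,x_0)$. Suppose that $\limsup_n\int_{B_\rho(x_0)}e_2[u_n](0)\le2\eps_\beta^2$ for some $\rho>0$. Then a subsequence converges near $(0,x_0)$, in $C_t(H^1\times L^2)$, to a solution $U$ with $XU=0$.
\end{lemma}

\begin{proof}
By (P2), $u_n$ equals a small solution near $(0,x_0)$, and a subsequence converges there in $L^2$. The difference $u_n-u_m$ solves a linear equation whose potential is small in $L^\infty L^{d/2}$. By Lemma \ref{cacc}, the sequence converges in $H^1$ near $(0,x_0)$. A further subsequence thus converges locally in energy at a time close to $0$. Conclude by (P1) and finite speed of propagation.
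\end{proof}

Fix $\varphi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$.

\begin{prop}\label{tree}
Let $|\ell|<1$ and $D=\partial_t+\ell\cdot\nabla$. Let $u_n$ be solutions on $[-1,1]$ such that $\int_{B_1}e_2[u_n](0)$ is bounded and
\[
\int_{\delta<|x|<1}e_2[u_n](0)\to0\quad\text{for all }\delta>0,\qquad\|Du_n\|_{L^2((-1,1)\times B_1)}\to0 .
\]
Then, after extraction, $\varphi\vec u_n(0)=\sum_{j=1}^J\vec Q^j_\ell[\lambda_n^j,c_n^j]+o_\HH(1)$. Here $J\ge0$, the $Q^j$ are steady states, $\lambda_n^j\to0$, $c_n^j\to0$, and \eqref{ortho} holds.
\end{prop}

\begin{proof}
Let $\eps\le\eps_{|\ell|}$ be small in terms of $\eps_0$ and $\ell$. We argue by induction on an integer $N$ with $\limsup_n\int_{B_1}e_2[u_n](0)\le N\eps^2$. If $N\le2$, Lemma \ref{regular} gives $\varphi\vec u_n(0)\to0$. In the inductive step we may assume that these integrals exceed $2\eps^2$.

Replace $u_n$ by the solution with data $\varphi\vec u_n(0)$. It equals the old one in $|x|+|t|<\frac12$. For some $\delta_n\to0$, it equals a small solution of norm $o(1)$ in $|x|>\delta_n+|t|$. Gluing these two descriptions defines it on
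\[
\{|t|\le1/8\}\cup\{|x|>\delta_n+|t|\},
\]
and $Du_n\to0$ in $L^2(\{|t|<1/8\})$.

Let $B_{\rho_n}(y_n)$ be a ball of smallest radius outside which $\int e_2[u_n](0)\le\eps^2$. Then $\rho_n>0$, $\rho_n\to0$ and $y_n\to0$. Put $\tilde u_n(t,x)=\rho_n^au_n(\rho_nt,y_n+\rho_nx)$. We claim that, after extraction,
\begin{equation}\label{claim}
\lim_{R\to\infty}\limsup_n\|\vec{\tilde u}_n(0)\|_{\HH(|x|>R)}=0,\qquad D\tilde u_n\to0\ \text{ in }L^2_\loc(\R^{1+d}).
\end{equation}

Let $u_n'$ be the Lorentz transform of $\tilde u_n$ for which $D$ becomes a multiple of $\partial_{t'}$. Its domain contains a slab $|t'|\le c/\rho_n$, on which it is a solution by (P3). By (P2) and (P3), it equals a small solution of norm $O(\eps)$ on $\{|t'|\le1,\ |x'|>C\}$. It also equals a small solution of norm $o(1)$ on the image of $\{|x|>\delta_n+|t|\}$.

Lemma \ref{levine} bounds $\partial\tilde u_n$ in $L^2_\loc$. Hence $\|\vec u_n'(t_n')\|$ is bounded for some $|t_n'|\le1$. Translate $t_n'$ to $0$ and apply a fixed dilation. The preceding facts show that Proposition \ref{small} applies, with $T_n$ a small multiple of $1/\rho_n$. Its conclusion on $\kappa_n$ is the second part of \eqref{claim}. Its conclusion on $\BB_n$ gives the first part, by (P2) and (P3).

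By \eqref{claim}, the measures $e_2[\tilde u_n](0)\,dx$ are tight. Let $\mathfrak n$ be their limit, and let $z_1,\dots,z_m$ be its atoms of mass at least $\eps^2$. By Lemma \ref{regular}, $\vec{\tilde u}_n(0)$ converges strongly, away from these points, to its weak limit. This limit has the form $(\Psi,-\ell\cdot\nabla\Psi)$, where $\Psi\in\dot H^1$ and
\[
-\Delta\Psi+(\ell\cdot\nabla)^2\Psi=F(\Psi)
\]
away from the $z_i$. Points have zero $H^1$ capacity, so the equation holds on $\R^d$. Thus the limit is zero or $\vec Q_\ell(0)$ for a steady state $Q$.

By the minimality of $\rho_n$, we have $\mathfrak n(\{z_i\})\le(N-1)\eps^2$. If $r_n\to0$ slowly enough, the solutions $r_n^a\tilde u_n(r_nt,z_i+r_nx)$ satisfy the hypotheses of the proposition with $N-1$, and
\[
\vec{\tilde u}_n(0)-\sum_i\varphi\Big(\frac{x-z_i}{r_n}\Big)\vec{\tilde u}_n(0)\to(\Psi,-\ell\cdot\nabla\Psi)\qquad\text{in }\HH .
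\]
Apply the induction hypothesis at each $z_i$. The resulting solitons have scales $o(1)$ and centers tending to $z_i$, which gives \eqref{ortho}.
\end{proof}

We return to the cone solution $u$ and the notation of Section \ref{s4}.

\begin{theorem}\label{seq}
A cone solution is bounded in $\HH$. Every sequence $t_n\to t_\infty$ has a subsequence along which
\begin{equation}\label{dec}
\vec u(t_n)=\vec u^L(t_n)+\sum_{j=1}^J\vec Q^j_{\ell_j}[\lambda_n^j,c_n^j]+o_\HH(1),
\end{equation}
where $|\ell_j|\le\beta$, $\lambda_n^j/t_n\to0$, $c_n^j/t_n\to\ell_j$, and \eqref{ortho} holds.
\end{theorem}

\begin{proof}
Assume first that $\|\vec u(t_n)\|$ is bounded, and fix $\beta<\beta'<1$. Propositions \ref{morawetz} and \ref{rad} give $\partial_tu_n+\frac xt\cdot\nabla u_n\to0$ in $L^2_\loc(\{|x|<t\})$. By Lemma \ref{regular}, after extraction, $e_2[u_n](1)\to0$ locally in $L^1$ on $\overline{B_{\beta'}}$ minus finitely many points. The rescaled $u^L$ tends to zero on $B_{\beta'}$. By \eqref{radiation}, we may therefore take these points in $\overline{B_\beta}$.

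Let $\ell$ be one of them. At distance $O(\rho)$ from $(1,\ell)$,
\[
|(\partial_t+\ell\cdot\nabla)u_n|\lesssim|Zu_n|+|u_n|+\rho|\partial u_n| .
\]
By \eqref{avg}, the solutions $r_n^au_n(1+r_nt,\ell+r_nx)$ satisfy the hypotheses of Proposition \ref{tree} if $r_n\to0$ slowly enough. That proposition and \eqref{radiation} give \eqref{dec}.

The terms in \eqref{dec} are asymptotically orthogonal, and $\lim_{t\to t_\infty}E(\vec u^L(t))\ge0$. Hence \eqref{mass} gives
\[
\limsup_n\|\vec u(t_n)\|^2\le A_0^2:=\sup_t\|\vec u^L(t)\|^2+dE(u),
\]
a bound independent of the sequence. By \eqref{avg}, there are sequences $t_n\to t_\infty$ along which $\vec u$ is bounded. If $\vec u$ were unbounded, continuity would give a sequence $t_n\to t_\infty$ with $\|\vec u(t_n)\|=A_0+1$. This is a contradiction. So $\vec u$ is bounded, and the first part applies to every sequence.
\end{proof}

\section{Convergence of the velocities and the rest masses}\label{s7}

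Fix $\beta<\beta_1<\beta_2<\beta_3<\beta_4<1$. Let $\chi$ be a radial nonincreasing cutoff, equal to $1$ on $B_{\beta_2}$ and supported in $B_{\beta_3}$. By Theorem \ref{seq},
\[
E_{\rm in}(t):=\int\chi(x/t)\,e[u]\ \longrightarrow\ E(u)-\lim_{t\to t_\infty}E(\vec u^L(t))\qquad\text{as }t\to t_\infty .
\]
If this limit is zero, no soliton ever appears in \eqref{dec}. We assume from now on that it is positive. For a compact set $K\subset B_1$, put
\[
\FF(t)=E_{\rm in}(t)-E_{\rm in}(2t),\qquad G_K(t)=\int_t^{2t}\!\!\int_{x/s\in K}\Big(e_2+\frac{u^2}{s^2}\Big)\,dx\,\frac{ds}s .
\]
For $I_l$ contained in the time interval of $u$, and for $t\in I_k$, let
\[
\sigma_l=\|v^*\|_l+\Big(\int_{I_l}\int_{|x|<2s}\frac{(Zu)^2}{s^3}\Big)^{1/2},\qquad\sigma(t)=2^{-c_0|k|/4}+\sum_l2^{-c_0|k-l|/4}\sigma_l .
\]
By Proposition \ref{morawetz}, $\int\sigma(t)^2\,dt/t<\infty$. Since $t\partial_t[t^au(t,ty)]=t^a(Zu)(t,ty)$,
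\begin{equation}\label{freeze}
\|t^au(t,t\,\cdot)-s^au(s,s\,\cdot)\|_{L^2(B_2)}\lesssim\sum_{I_l\cap[s,t]\ne\emptyset}\sigma_l\qquad(s<t).
\end{equation}

Along a sequence satisfying \eqref{dec}, formulas \eqref{mass} and \eqref{Lexp} give, for $\psi\in C_c^\infty(B_1)$,
\begin{equation}\label{limits}
\int\psi(x/t_n)\big(\LL[u],\,e[u],\,-\partial_tu\nabla u\big)(t_n)\to\sum_j\psi(\ell_j)M(Q^j)\,\big(1,\gamma_{\ell_j},\gamma_{\ell_j}\ell_j\big).
\end{equation}
By \eqref{id}, the first component changes by $o(1)$ on $[t_n/4,4t_n]$. Applying Theorem \ref{seq} to sequences in these intervals, we get
\begin{equation}\label{window}
\sup_{1/4\le t\le4}\int_{x/t\in K}e_2[u_n]\to0\qquad\text{for compact }K\subset B_1\setminus\{\ell_1,\dots,\ell_J\}.
\end{equation}

\begin{lemma}\label{edge}
Let $b(t)=\|t^au(t,t\,\cdot)\|_{L^2(\beta_1<|y|<\beta_4)}$. For $t$ near $t_\infty$, on the region $\Omega=\{t/4\le s\le4t,\ \beta_3s<|x|<2s\}$,
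\[
\|u\|_{S(\Omega)}+\sup_{\{s\}\times\partial B_r\subset\Omega}\|u(s)\|_{L^q(\partial B_r)}\lesssim b(t)+\sigma(t).
\]
\end{lemma}

\begin{proof}
The function $z=(1-\chi)u-v^*$ is supported in $|x|\le t$, and
\[
\Box z=|u|^{p-1}(z+v^*)-F(v^*)-[\Box,\chi]u .
\]
The factor $z+v^*$ is supported in $|x|>\beta t$, where Lemma \ref{layer} applies. On the shell $\beta_1<|x|/t<\beta_4$, the $L^{2^*}$ norm of $u$ tends to zero. We may thus estimate the commutator by Lemma \ref{cacc} and \eqref{freeze}. This gives
\[
\|\Box z\|_{L^1L^2(I_l)}\le C\eps^{p-1}\|z\|_l+C_\chi m_l,\qquad m_l=b(2^l)+\sigma_{l-1}+\sigma_l+\sigma_{l+1}.
\]
Start from a time $2^{k_0}$ near $t_\infty$. Since $\eps$ is small, Lemma \ref{free}(b) and induction on $k$ yield
\[
\|z\|_k\lesssim2^{-c_0(k-k_0)/2}+\sum_{k_0\le l\le k}2^{-c_0(k-l)/2}m_l .
\]
Keep $k_0$ fixed if $t_\infty=\infty$, and let $k_0\to-\infty$ if $t_\infty=0$. Finally, compare $b(2^l)$ with $b(t)$ by \eqref{freeze}.
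\end{proof}

\begin{lemma}\label{flux}
Let $t_n$ satisfy \eqref{dec}, and let $K\subset B_1\setminus\{\ell_1,\dots,\ell_J\}$ be compact. Along a subsequence, and for some constant $C$,
\[
\FF(t_n)\ge-C\sigma(t_n)^2,\qquad G_K(t_n)\le C\big(\sigma(t_n)^2+|\FF(t_n)|\big).
\]
\end{lemma}

\begin{proof}
We work with $u_n$, and now denote by $\lambda_n^j\to0$ and $c_n^j\to\ell_j$ the rescaled parameters. Put
\[
\varrho_n(x)=\min_j\big(|x-c_n^j|+\lambda_n^j\big),\qquad\MM_n(\rho)=\sigma(t_n)+\|u_n(1)\|_{L^2(|x|<2,\ \varrho_n\ge\rho)} .
\]

\emph{Step 1: a doubling estimate.} We claim that, after extraction, there are $N$ and $\rho_1>0$ such that
\begin{equation}\label{doubling}
\MM_n(\rho)\le\rho^{-N}\MM_n(\rho_1)\qquad(0<\rho\le1).
\end{equation}
For $N\in\{\frac54,\frac94,\frac{13}4,\dots\}$, let $r_n(N)$ maximize $\rho^N\MM_n(\rho)$ on $(0,1]$. If \eqref{doubling} fails, then $r_n(N)\to0$ for every $N$. By a diagonal extraction, we may assume that the ratios of each $r_n(N)$ to the finitely many sequences
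\begin{equation}\label{scales}
\lambda_n^i,\qquad|c_n^i-c_n^{i'}|
\end{equation}
converge in $[0,\infty]$.

Fix $N$ and write $r_n=r_n(N)$. For $0<R\le1/r_n$,
\begin{equation}\label{max}
\MM_n(Rr_n)\le R^{-N}\MM_n(r_n),\qquad\text{and in particular}\quad\sigma(t_n)\le r_n^N\MM_n(r_n).
\end{equation}
Take $R=2$. For some $j$ with $\lambda_n^j\le2r_n$, the norm of $u_n(1)$ in $L^2(\varrho_n\ge r_n,\ |x-c_n^j|\le2r_n)$ is then at least $c\,\MM_n(r_n)$. Set
\[
\hat u_n(t,x)=r_n^au_n(1+r_nt,c_n^j+r_nx),\qquad Y_n=r_n\MM_n(r_n)^{-1}\hat u_n .
\]
The functions $r_n^{-1}\varrho_n(c_n^j+r_nx)$ converge locally uniformly to a function $\varrho$. It has finitely many zeros, and $\varrho(x)-|x|$ is bounded. By \eqref{dec} and \eqref{ortho}, the data of $\hat u_n$ converge locally on $\{\varrho>0\}$ to those of a traveling wave $\Psi(x-t\ell_j)$, which may be zero.

Near a point $(0,x_0)$ with $\varrho(x_0)>0$, the solutions $\hat u_n$ are thus small and converge in $L^\infty L^{2^*}$. We have $\Box Y_n=|\hat u_n|^{p-1}Y_n$. By \eqref{max} and \eqref{freeze}, $Y_n$ is bounded in $L^2$ near $(0,x_0)$, and
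\[
\Big(\partial_t+\frac{c_n^j+r_nx}{1+r_nt}\cdot\nabla\Big)Y_n\to0\qquad\text{in }L^2 .
\]
Lemma \ref{cacc} bounds $Y_n$ in $H^1$ there. Hence $Y_n(0)$ converges in $L^2_\loc(\{\varrho>0\})$ to some $Y\ne0$ with
\begin{equation}\label{Y}
-\Delta Y+(\ell_j\cdot\nabla)^2Y=|\Psi|^{p-1}Y,\qquad\|Y\|_{L^2(\varrho>R)}\le R^{-N}\quad(R>0).
\end{equation}
A linear change of variables turns this operator into $-\Delta$.

Suppose that $r_n$ is comparable to none of the sequences \eqref{scales}. Then $\Psi=0$ and $\varrho(x)=|x|$. In the new variables, each spherical harmonic component of $Y$ is a combination of two integer powers of $r$. As $N+d/2$ is not an integer, \eqref{Y} forces $Y=0$, a contradiction.

So one of the sequences \eqref{scales} is comparable to $r_n(N)$ for infinitely many $N$. Let $Y$ be the limit obtained for one of these exponents. Inequality \eqref{max} for the others shows that $\|Y\|_{L^2(|x|>R)}$ decays faster than any power of $R$. Steady states are bounded and $O(|x|^{2-d})$; see \cite[Section 3]{DKMcompact}. Thus $|\Psi|^{p-1}\lesssim(1+|x|)^{-4}$. The Kelvin transform of $Y$ therefore solves a Schr\"odinger equation with bounded potential near $0$, and it vanishes to infinite order there. By strong unique continuation \cite{Aro}, $Y=0$ on the connected set $\{\varrho>0\}$. This contradiction proves \eqref{doubling}.

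\emph{Step 2: the sign of the flux.} We may take $\rho_1<\beta_1-\beta$. Let $\MM_n=\MM_n(\rho_1)$, which tends to $0$, and now put $Y_n=u_n/\MM_n$. By \eqref{doubling}, \eqref{freeze}, \eqref{window} and Lemma \ref{cacc}, $Y_n$ is locally bounded in $H^1$ on
\[
\Omega=\{1/4<t<4,\ x/t\in B_1\setminus\{\ell_1,\dots,\ell_J\}\}.
\]
With Sobolev's inequality and \eqref{window}, this gives $G_K(t_n)+|\FF(t_n)|\lesssim\MM_n^2$. The lemma follows if $\MM_n\lesssim\sigma(t_n)$ along a subsequence. It remains to prove that $\FF(t_n)\ge c\MM_n^2$ when $\sigma(t_n)=o(\MM_n)$.

In that case $Y_n$ converges to a self-similar function $Y=t^{-a}h(x/t)$, with $h=0$ for $|y|>1$. By Lemma \ref{edge}, the $L^2$ norm of $Y_n(1)$ does not concentrate at $|x|=1$. Hence $h\ne0$. The same lemma shows that $\Box Y_n\to0$ near the cone. Thus $\Box Y=0$ in $\Omega$ and also across $|x|=t$, in the sense of distributions. By ellipticity, $h$ is analytic on $B_1\setminus\{\ell_1,\dots,\ell_J\}$. So it does not vanish identically on $\beta<|y|<1$.

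Lemma \ref{cacc}, applied to $Y_n-Y$, gives strong convergence in $H^1_\loc(\Omega)$. By the energy identity,
\[
\frac{\FF(t_n)}{\MM_n^2}\to\log2\int-\chi'(r)\,\Phi(r)\,dr,\quad\Phi(r)=\int_{\partial B_r}\Big(-\partial_tY\partial_rY-\frac r2|\partial Y|^2\Big)\Big|_{t=1}.
\]
The flux $\Phi$ is the sum of the fluxes of the spherical harmonic components of $Y$. Each of these is constant on $(\beta,1)$, by self-similarity and conservation of energy. A component $f(r)$ of $h$, of degree $k$, vanishes for $r>1$ and solves across $r=1$
\[
(1-r^2)f''+\Big(\frac{d-1}r-dr\Big)f'-\Big(\frac{k(k+d-2)}{r^2}+\frac{d(d-2)}4\Big)f=0 .
\]
The indicial roots at $r=1$ are $0$ and $\frac12$. The solution of index $0$, extended by zero, produces a nonzero Dirac mass. Hence $f=g\,(1-r)^{1/2}(1+O(1-r))$ for a constant $g$. Its flux is
\[
r^{d-1}\Big(\frac r2(1-r^2)f'^2+a(1-r^2)ff'-\frac r2\Big(a^2+\frac{k(k+d-2)}{r^2}\Big)f^2\Big),
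\]
which tends to $g^2/4$ as $r\to1$. Therefore $\Phi$ is a positive constant.
\end{proof}

\begin{prop}\label{fixed}
The measure $\sum_jM(Q^j)\delta_{\ell_j}$ associated with \eqref{dec} does not depend on the sequence.
\end{prop}

\begin{proof}
Fix one sequence $t_n$ satisfying \eqref{dec}. Write its measure as $\sum_kM_k\delta_{\ell_k}$, with distinct $\ell_k$. Choose $\delta$ so small that the balls $B_{4\delta}(\ell_k)$ are disjoint and contained in $B_{\beta_1}$. Let $\psi_k$ be a cutoff equal to $1$ on $B_{2\delta}(\ell_k)$ and supported in $B_{3\delta}(\ell_k)$. Put
\[
K=\overline{B_{\beta_3}}\setminus\bigcup_kB_{2\delta}(\ell_k),\quad O=B_{\beta_4}\setminus\bigcup_k\overline{B_\delta(\ell_k)},\quad g(t)=\int_{x/t\in O}|\partial u(t)|^2 .
\]
The function $g$ is continuous and $g(t_n)\to0$. By \eqref{mass}, a sequence along which $g\le M(W)$ has no limiting velocity in $O$. Arguing by contradiction with Theorem \ref{seq} and Lemma \ref{flux}, we obtain one constant $C$ such that
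\begin{equation}\label{unif}
\FF(t)\ge-C\sigma(t)^2,\qquad G_K(t)\le C\big(\sigma(t)^2+|\FF(t)|\big)
\end{equation}
for all $t$ near $t_\infty$ with $g(t)\le M(W)$.

Let $t_n'$ lie between $t_n$ and $t_\infty$, and suppose that $g\le M(W)$ between $t_n$ and $t_n'$. Cover this interval by consecutive intervals $[s_i,2s_i]$ whose left endpoints belong to it. As $n\to\infty$, we have $\sum_i\sigma(s_i)^2\to0$. The telescoping sum $\sum_i\FF(s_i)$ also tends to $0$, because $E_{\rm in}$ converges. Then \eqref{unif} gives $\sum_i|\FF(s_i)|\to0$ and $\sum_iG_K(s_i)\to0$.

By \eqref{id} and the local conservation laws, the three integrals in \eqref{limits}, with $\psi=\psi_k$, change by $o(1)$ between $t_n$ and $t_n'$. Extract a decomposition along $t_n'$, with masses $M_j'$ and velocities $\ell_j'$. Each $\ell_j'$ lies in some $\overline{B_\delta(\ell_k)}$. Summing over those in the $k$-th ball,
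\[
\sum_jM_j'=M_k,\qquad\sum_jM_j'\gamma_{\ell_j'}(1,\ell_j')=M_k\gamma_{\ell_k}(1,\ell_k).
\]
It follows that
\[
\sum_jM_j'\Big(\gamma_{\ell_j'}\gamma_{\ell_k}(1-\ell_j'\cdot\ell_k)-1\Big)=0 .
\]
Each term is nonnegative, and vanishes only if $\ell_j'=\ell_k$. So $t_n'$ has the same measure as $t_n$, and $g(t_n')\to0$.

In particular, $t_n'$ cannot be the first time beyond $t_n$ at which $g=M(W)$. Hence $g<M(W)$ near $t_\infty$. Any sequence tending to $t_\infty$ has a subsequence that can serve as $t_n'$, and the proposition follows.
\end{proof}

\section{Conclusion of the proof}\label{s8}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $T_+=\infty$. For large $R$, the data are small on $|x|>R$. By (P2), $u(t-R)$ is a cone solution on $[R,\infty)$. Theorem \ref{seq} and Proposition \ref{fixed} give Case II.

Suppose now that $T_+<\infty$ and that $\vec u(s_n)$ is bounded for some sequence $s_n\to T_+$. After extraction, $\vec u(s_n)\rightharpoonup\vec v_0$ in $\HH$, and $e_2(s_n)\,dx$ converges to a finite measure. Let $\mathcal S$ be the finite set of its atoms of mass above a small fixed constant.

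By (P2) at a time $s_n$ close to $T_+$, $u$ equals a small solution near each point $(T_+,x)$ with $x\notin\mathcal S$. The same holds near spatial infinity, by (P2) at time $0$. Hence $\vec u(t)\to\vec v_0$ strongly outside any neighborhood of $\mathcal S$. Let $v$ be the solution with $\vec v(T_+)=\vec v_0$. By finite speed of propagation, for $t$ near $T_+$,
\[
u=v\qquad\text{outside}\quad\bigcup_{x_*\in\mathcal S}\{|x-x_*|<T_+-t\}.
\]

Fix $x_*\in\mathcal S$. Near $(T_+,x_*)$, $v$ equals a small solution $v^*$ of arbitrarily small norm. Define $u^*=u$ in $|x-x_*|<T_+-t$ and $u^*=v^*$ elsewhere. In the variables $(T_+-t,x-x_*)$, $u^*$ is a cone solution with $t_\infty=0$. Moreover, $u-v$ is the sum of the functions $u^*-v^*$ over $x_*\in\mathcal S$.

Apply Theorem \ref{seq} and Proposition \ref{fixed} to each $u^*$. Time reversal changes the sign of the velocities, and we obtain the assertions of Case I. If no soliton appeared, $\vec u(t)$ would converge to $\vec v_0$ in $\HH$, and $T_+$ would not be maximal. Thus $K\ge1$.
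\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
By \cite[Theorem 1]{DKMglobal}, $u$ is defined on $\R$. Apply Case II in each time direction. A free wave tends weakly to zero as $|t|\to\infty$, whatever the scaling and the translation. If there were no soliton, compactness would therefore give $\vec u(t_n)\to0$, and hence $u=0$.

So there is a soliton. By compactness, the energy of $\vec u(t_n)$ is concentrated at a single scale and position. Thus there is exactly one soliton, and the radiation vanishes. By \eqref{mass}, its velocity is $\ell=P/E$ in both time directions. With $D=\partial_t+\ell\cdot\nabla$, we obtain $\|Du(t)\|_{L^2}\to0$ as $t\to\pm\infty$.

For any $t_0$, the solutions $n^au(t_0+nt,nx)$ then satisfy the hypotheses of Proposition \ref{tree}. Since $DQ_\ell=0$, its conclusion gives $Du(t_0)=0$. Hence $u(t,x)=\Psi(x-t\ell)$, and a linear change of variables shows that $u=Q_\ell$ for a steady state $Q$.
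\end{proof}

\begin{thebibliography}{99}

\bibitem{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem{CHS3} X. Chen, J. Holmer, S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{CHS5} X. Chen, J. Holmer, S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.

\bibitem{CHS} X. Chen, J. Holmer, S. Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.

\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in six space dimensions}, arXiv:2201.01848.

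\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017), 798--862.

\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022), 779--871.

\bibitem{DKMsmall} T. Duyckaerts, C. Kenig, F. Merle, \emph{Universality of the blow-up profile for small type II blow-up solutions of the energy-critical wave equation: the nonradial case}, J. Eur. Math. Soc. 14 (2012), 1389--1454.

\bibitem{DKM13} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013), 75--144.

\bibitem{DKMcompact} T. Duyckaerts, C. Kenig, F. Merle, \emph{Solutions of the focusing nonradial critical wave equation with the compactness property}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016), 731--808.

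\bibitem{DKMglobal} T. Duyckaerts, C. Kenig, F. Merle, \emph{Global existence for solutions of the focusing wave equation with the compactness property}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1675--1690; arXiv:1504.04692.

\bibitem{DKMsp} T. Duyckaerts, C. Kenig, F. Merle, \emph{Scattering profile for global solutions of the energy-critical wave equation}, J. Eur. Math. Soc. 21 (2019), 2117--2162.

\bibitem{DKModd} T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023), 1--92.

\bibitem{Hor} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023), Paper 18.

\bibitem{JLS} J. Jendrej, A. Lawrie, W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi 13 (2025).

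\bibitem{KM} C. Kenig, F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008), 147--212.

\bibitem{Lev} H. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. 192 (1974), 1--21.

\bibitem{MZ} F. Merle, H. Zaag, \emph{Determination of the blow-up rate for the semilinear wave equation}, Amer. J. Math. 125 (2003), 1147--1164.

\bibitem{ST} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010), 231--264.

\bibitem{Tru} N. Trudinger, \emph{Remarks concerning the conformal deformation of Riemannian structures on compact manifolds}, Ann. Scuola Norm. Sup. Pisa 22 (1968), 265--274.

\end{thebibliography}

\end{document}
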